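\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbf M}
\newcommand{\F}{\mathbf F}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\X}{\mathfrak X}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Touch}{Touch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title[Weighted Morse index bounds in all dimensions]{Weighted Morse index bounds for min-max free boundary minimal hypersurfaces in all dimensions}
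\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On any compact Riemannian manifold of dimension $n+1\geq3$, with or without boundary, we show that the width of a $k$-parameter class of mod $2$ relative cycles is achieved by an optimally regular free boundary minimal hypersurface whose components of higher multiplicity are stable. Its Morse index, counted with multiplicity and with no constraint along the touching set, is at most $k$. In particular, under positive Ricci curvature the volume spectrum is achieved with multiplicity one in every dimension. When $n+1\leq7$ and the metric is generic, we prove that the $k$-width is achieved with index exactly $k$.
\end{abstract}
\maketitle

\section{Introduction}

Morse theory predicts that a critical point found by min-max over $k$-parameter families has index at most $k$, with equality in the non-degenerate case. Critical points of the area functional carry multiplicities, may be singular in high dimensions, and may touch the ambient boundary. The prediction therefore takes the following form (cf.\ \cite{MN16,MN21}).

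\begin{question}\label{Q}
Is a $k$-parameter width always achieved by a minimal hypersurface $\sum m_i\Sigma_i$ with $\sum m_i\Ind(\Sigma_i)\leq k$? For a generic metric, does equality hold for the $k$-width $\omega_k$?
\end{question}

For closed manifolds of dimension $3\leq n+1\leq7$, Marques and Neves \cite{MN16} proved the unweighted bound $\sum\Ind(\Sigma_i)\leq k$ in the theory of Almgren, Pitts \cite{Pi} and Schoen--Simon \cite{SS}. Zhou's multiplicity one theorem \cite{Zh} gives the weighted bound for $\omega_k$ and, together with \cite{MN21}, the generic equality; see also Chodosh--Mantoulidis \cite{CM}. In higher dimensions, Y.~Li \cite{Li} proved the unweighted bound for $\omega_k$, with the components of multiplicity at least three stable. He left open the case of multiplicity two.

For manifolds with boundary and $3\leq n+1\leq 7$, the regularity theory is due to Li and Zhou \cite{LZ}. Guang, Li, Wang and Zhou \cite[Theorem 2.1]{GLWZ} proved the unweighted bound for an index that only counts variations supported away from the set where the hypersurface touches $\partial M$. Sun, Wang and Zhou \cite{SWZ} proved generic properness and multiplicity one for $\omega_k$ in the same dimensions, and Jiao, Zhao and Zhu \cite{JZZ} obtained the generic equality for $k=1$. Very recently Bellettini, Li, Parise and Sarnataro \cite{BLPS} extended the existence and regularity theory to all dimensions.

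In this paper we answer the first part of Question \ref{Q} in all dimensions, and the second part in all dimensions in which min-max hypersurfaces are known to be smooth.

\begin{theorem}[Weighted index upper bound, simplified version]\label{T:simple}
In a compact Riemannian manifold of dimension $n+1\geq3$ with possibly empty boundary, the width of any $k$-parameter class of mod $2$ relative cycles is achieved by a free boundary minimal hypersurface $\sum m_i\Sigma_i$, smooth outside a set of dimension at most $n-7$, such that
\[\sum_i m_i\Ind(\Sigma_i)\leq k.\]
Here $\Ind$ counts all variations, including those that move the touching set. Every component with $m_i\geq2$ is stable, and so is its two-sided cover.
\end{theorem}

The precise statement is Theorem \ref{T:main}. For $\omega_k$ and $n+1\leq7$ it can also be deduced from \cite{Zh,SWZ} by approximation. For $n+1\geq8$ it is new even when $\partial M=\emptyset$, where it settles the case left open in \cite{Li}. Stable components of multiplicity two do occur \cite{WZ}. Our argument relies on the cancellation of two sheets modulo $2$, so we make no claim about integer coefficients, which \cite{GLWZ} also allows.

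\subsection*{Multiplicity one in all dimensions}
For closed manifolds, the following was known when $n+1\leq7$ or $k=1$, and was expected in general; see the introduction of \cite{Li}.

\begin{theorem}\label{T:ricci}
Let $n+1\geq3$. Suppose that $\Ric>0$ and $\partial M$ is convex or empty, or that $M\subset\mb R^{n+1}$ is a domain whose boundary has positive definite second fundamental form. Then each $\omega_k$ is the area of an optimally regular free boundary minimal hypersurface of multiplicity one and index at most $k$.
\end{theorem}
\begin{proof}
Suppose that a component $\Sigma$ in Theorem \ref{T:main} has higher multiplicity. Its singular set is $\mc H^{n-2}$-null and its area ratios are bounded. So we may test the stability inequality with cut-off functions that tend to $1$ and whose Dirichlet energies tend to $0$. This gives
\[\int_\Sigma\big(\Ric(\nu,\nu)+|A|^2\big)+\int_{\partial\Sigma}h^{\partial M}(\nu,\nu)\leq0,\]
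which is impossible in the first case. In the second case it forces $\partial\Sigma=\emptyset$. The first variation along the position vector field then gives $\Area(\Sigma)=0$, a contradiction.
\end{proof}

\subsection*{Morse index for generic metrics}
The bound in Theorem \ref{T:simple} is attained for every $k$.

\begin{theorem}[Index equality]\label{T:equality}
Let $M^{n+1}$ be a compact manifold with boundary and $3\leq n+1\leq7$. For a $C^\infty$-generic metric and every $k\geq1$, there is a smooth, two-sided, properly embedded free boundary minimal hypersurface $\Sigma_k$, possibly disconnected, with
\[\Area(\Sigma_k)=\omega_k(M,g)\quad\text{and}\quad\Ind(\Sigma_k)=k.\]
\end{theorem}

\subsection*{Main ideas of the proof}
The proofs in \cite{Zh,SWZ,Li} pass through min-max theories for prescribed or constant mean curvature. We work directly with the area functional.

First, Pitts' combinatorial argument yields cycles whose mass cannot be locally lowered by $\Lambda\delta$ without first being raised by $\delta$, for a \emph{fixed} $\Lambda$. Proportional barriers of this kind are used in \cite{CD,DR} to prove regularity. We use them to separate sheets. By the logarithmic cut-off behind the catenoid estimate \cite{KMN}, two sheets at distance $d$ can be cancelled over a small disk at a cost of $o(d^2)$. So the sheets of a local replacement are much more than $\sqrt\delta$ apart.

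Second, the normalized distance between the sheets should converge to a positive Jacobi field, as in \cite{Sh,CM,Zh}. However, replacements exist only locally, and those in overlapping regions need not be related. We tie them together with a conformal factor that is bounded in $C^2$ and penalizes displacements larger than a multiple of $\sqrt\delta$. The remaining ambiguity is negligible compared with the distance between the sheets, so the local Jacobi fields patch together.

Third, minimal hypersurfaces obey interior estimates that do not depend on $\partial M$. A boundary that is generic relative to these estimates can only be touched along a set of zero capacity. This replaces generic properness, whose proof needs smoothness.

Finally, we avoid hypersurfaces of large index by a short variant of the deformations of \cite{MN16,Li}, which needs no bumpy metrics. The lower bound follows the strategy of \cite{MN21}.

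Section \ref{S:def} contains the definitions and the results we quote. Sections \ref{S:am} and \ref{S:deform} set up the min-max theory, and Section \ref{S:mult} treats components of higher multiplicity. The upper bound is proved in Section \ref{S:index} and the equality in Section \ref{S:lower}. The appendix contains an interpolation lemma.

\section{Definitions and main results}\label{S:def}

Let $(M^{n+1},g)$, $n\geq2$, be smooth, compact and connected, regarded as a domain in a closed manifold $\widetilde M$. Open sets are relatively open in $M$, and $B_r(p)$ is the intersection of $M$ with a ball of $\widetilde M$. Let $\X$ be the space of smooth vector fields tangent to $\partial M$. \emph{Stationary} means stationary with respect to $\X$.

We write $\mc Z=\mc Z_n(M,\partial M;\mb Z_2)$ and identify a relative cycle $T$ with its representative that has no mass on $\partial M$. The mass $\M$, the flat norm $\mc F$, the varifold $|T|$, the measure $\|T\|$ and the metric $\F(S,T)=\mc F(S-T)+\F(|S|,|T|)$ are as in \cite[\S3]{GLWZ}. For a set $E$ of finite perimeter, $\partial E\in\mc Z$ is its reduced boundary in the interior of $M$. A family of cycles $T_x$ has \emph{no concentration of mass} if $\sup_{x,p}\|T_x\|(B_r(p))\to0$ as $r\to0$. This holds for compact $\F$-continuous families.

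\begin{definition}
A \emph{$k$-parameter class} is a non-empty set $\Pi$ of $\F$-continuous maps $\Phi:X\to\mc Z$, defined on finite simplicial complexes of dimension at most $k$, that contains every $\F$-continuous map homotopic in the flat topology to one of its elements. Its \emph{width} is $L=\mathbf L(\Pi)=\inf_{\Phi\in\Pi}\sup_x\M(\Phi(x))$. A \emph{min-max sequence} is a sequence $\Phi_i\in\Pi$ with $\sup\M(\Phi_i)\to L$.
\end{definition}

The homotopy classes of \cite{GLWZ} are examples. So is the class $\mc P_k$ of such maps with $\Phi^*\bar\lambda^k\neq0$, where $\bar\lambda$ generates the first $\mb Z_2$-cohomology of the component of $0$ in $\mc Z$. Its width is $\omega_k$ \cite[\S7.1]{GLWZ}.

A point of $\spt\|V\|$ is \emph{regular} if near it $V$ is an integer multiple of a smooth embedded minimal hypersurface in $M$ whose boundary, if any, lies in $\partial M$ and meets it orthogonally. A stationary varifold $V$ is \emph{regular} if the other points of its support form a set that is empty for $n\leq6$ and has Hausdorff dimension at most $n-7$ for $n\geq7$. In this case each component of the regular set is itself stationary, so its area is bounded below by the monotonicity formula. Thus $V=\sum m_i|\Sigma_i|$ is a finite sum over these components, which we call free boundary minimal hypersurfaces (FBMHs). We put $\Touch(\Sigma)=(\Sigma\cap\partial M)\setminus\partial\Sigma$.

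For compactly supported normal fields $v$ and functions $\phi$ on a FBMH $\Sigma$, set
\begin{align*}
Q_\Sigma(v,v)&=\int_\Sigma\big(|\nabla^\perp v|^2-(\Ric(\nu,\nu)+|A|^2)|v|^2\big)-\int_{\partial\Sigma}h^{\partial M}(\nu,\nu)|v|^2,\\
q_\Sigma(\phi,\phi)&=\int_\Sigma\big(|\nabla\phi|^2-(\Ric(\nu,\nu)+|A|^2)\phi^2\big)-\int_{\partial\Sigma}h^{\partial M}(\nu,\nu)\phi^2.
\end{align*}
Here $\nu$ is a local unit normal, and test fields need not vanish on $\partial\Sigma$ or on $\Touch(\Sigma)$. The \emph{Morse index} $\Ind(\Sigma)$ is the maximal dimension of a space on which $Q_\Sigma$ is negative definite. It is at least the index defined in \cite{GLWZ}. We call $\Sigma$ \emph{strongly stable} if $q_\Sigma\geq0$. By Kato's inequality, this implies that $\Sigma$ and its two-sided cover have index zero.

\begin{theorem}[Weighted index upper bound]\label{T:main}
Let $n+1\geq3$ and let $\Pi$ be a $k$-parameter class. There is a regular varifold $V=\sum m_i|\Sigma_i|$ with $\|V\|(M)=\mathbf L(\Pi)$ such that
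\begin{enumerate}[label=(\roman*)]
\item $\Sigma_i$ is strongly stable whenever $m_i\geq2$;
\item $\sum m_i\Ind(\Sigma_i)\leq k$.
\end{enumerate}
\end{theorem}

We use the following known results.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F:basic} \cite[\S3]{LZ}. In the flat topology, mass is lower semicontinuous and mass-bounded closed sets are compact. Convergence in $\F$ is equivalent to flat convergence together with convergence of the masses. If $T_i\to T$ in the flat topology, then $T_i=T+\partial E_i$ for large $i$, with $\Vol(E_i)\to0$.

\item\label{F:approx} \cite[Theorems 4.12, 4.14]{LZ}, \cite[\S2]{LMN}, combined as in \cite[proof of Theorem 4.5]{GLWZ}. Let $\Phi:X\to\mc Z$ be flat continuous with no concentration of mass. There are $\M$-continuous maps $\Phi^l$, flat homotopic to $\Phi$, such that whenever $x_l\to x$,
\[\mc F(\Phi^l(x_l)-\Phi(x))\to0,\qquad\limsup_l\M(\Phi^l(x_l))\leq\limsup_{y\to x}\M(\Phi(y)).\]
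By \ref{F:basic}, $\Phi^l(x_l)\to\Phi(x)$ in $\F$ if $\Phi$ is $\F$-continuous at $x$.

\item\label{F:min} \cite{Gr}, \cite[Theorem 4.7]{GLWZ}, \cite[\S2]{SWZ}. A relative cycle that locally minimizes mass in an open set is regular there, with multiplicity one and empty touching set.

\item\label{F:reg} Let $V$ be stationary. Suppose that each $p\in M$ has a radius $r_p>0$ such that, for every annulus $A\Subset B_{r_p}(p)\setminus\{p\}$, there are cycles $T_j$ with $|T_j|\to V$ and numbers $\epsilon_j\to0$, $\delta_j'>0$ with this property: if $S_0=T_j,S_1,\dots,S_l$ satisfy $\spt(S_a-T_j)\subset A$, $\mc F(S_a-S_{a-1})\leq\delta_j'$ and $\M(S_a)\leq\M(T_j)+\delta_j'$, then $\M(S_l)\geq\M(T_j)-\epsilon_j$. Then $V$ is regular. This is \cite[Theorem 5.2]{LZ} for $n\leq6$, extended to all $n$ in the proof of \cite[Theorem 1.8]{BLPS}. The coefficient group enters only through \ref{F:min}; see \cite[Theorem 4.6]{GLWZ}.

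\item\label{F:cpt} \cite[Theorem 1.1]{BLPS}. Let $g_j\to g$ smoothly. Let $\Gamma_j$ be two-sided, stable, embedded free boundary minimal hypersurfaces for $g_j$ in an open set $U$, with bounded areas and $\mc H^{n-2}$-null singular sets. Then a subsequence converges to a varifold that is regular in $U$, smoothly and graphically near each regular point. The statement in \cite{BLPS} is for a fixed metric. It is deduced from local sheeting theorems whose constants depend only on $n$ and on bounds for the geometry, and these bounds are uniform along $g_j$. We use varying metrics only in Proposition \ref{P:closed}.

\item\label{F:SS} \cite[Theorem 1 and \S6]{SS}. Away from $\partial M$, let $g_j$ be smooth metrics, bounded in $C^2$ and converging to $g$ in $C^1$. If $\Gamma_j$ are as in \ref{F:cpt} and converge as varifolds to $m|\Sigma|$ with $\Sigma$ smooth, then locally $\Gamma_j$ consists of $m$ disjoint smooth graphs converging to $\Sigma$ in $C^1$.

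\item\label{F:SWZ} \cite[Theorems 1.1, 1.3]{SWZ}. Let $n\leq6$ and let $g$ be generic. Then every FBMH is non-degenerate and has empty touching set, and each $\omega_k$ is the area of a disjoint union of two-sided FBMHs.
\end{enumerate}

We also use the following standard fact. If $C\subset\Sigma$ is relatively closed and has locally finite $\mc H^{n-2}$-measure, then it has zero capacity: every test field on $\Sigma$ is a $W^{1,2}$-limit of cut-offs of itself that vanish near $C$. Removing $C$ therefore changes neither the index nor strong stability.

\section{Quantitative almost minimizing property}\label{S:am}

Fix a $k$-parameter class $\Pi$ of width $L$, and put $N=3^{2k+1}$ and $\Lambda=2N+1$.

\begin{definition}
A \emph{deformation} of $T$ supported in a compact set $K$ is a path $T_t=T+\partial E_t$, $t\in[0,1]$, with no concentration of mass, where $E_0=\emptyset$, $E_t\subset K$ and $t\mapsto E_t$ is continuous in $L^1$. It is a deformation \emph{in} an open set $U$ if $K\subset U$. We say that $T$ is \emph{$\delta$-almost minimizing in $U$} if every deformation in $U$ with $\sup_t\M(T_t)\leq\M(T)+\delta$ satisfies $\M(T_1)\geq\M(T)-\Lambda\delta$.
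\end{definition}

Deformations can be reversed and concatenated. Call a family of open sets \emph{separated} if $\dist(U,U')>\min\{\diam U,\diam U'\}$ for any two of its members.

\begin{definition}
A cycle is \emph{$\delta$-tight} if it is $\delta$-almost minimizing in at least one member of every separated family of $N$ sets. A \emph{tight sequence} is a sequence of $\delta_j$-tight cycles $T_j$ with $0<\delta_j\to0$ and $\M(T_j)\to L$.
\end{definition}

The next result is Pitts' argument \cite[4.10]{Pi} with the constants recorded; compare \cite{DR}.

\begin{proposition}\label{P:pitts}
Let $\delta>0$ and let $\Phi\in\Pi$ be $\M$-continuous with $\sup\M(\Phi)\leq L+\delta$. Then some $\Phi(x)$ with $\M(\Phi(x))\geq L-\Lambda\delta$ is $\delta$-tight.
\end{proposition}
\begin{proof}
Suppose not. Embed $X$ in $\mb R^{2k+1}$ and let $Y=\{x:\M(\Phi(x))\geq L-\Lambda\delta\}$. Take a cubical grid. For each closed cube $c$ meeting $Y$, pick $x_c\in c\cap Y$ and let $\hat c$ be the concentric open cube of twice the side. If the grid is fine enough, then $\M(\Phi(x)-\Phi(x_c))\leq\delta/2$ on $\hat c\cap X$. Each $\hat c$ meets at most $N-1$ others, which we call its neighbours.

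For each $c$ there is a separated family of $N$ sets in none of which $\Phi(x_c)$ is $\delta$-almost minimizing. We select a member $U_c$ of each family so that neighbours receive disjoint sets. Among all remaining sets of all unassigned cubes, take one of least diameter and assign it to its cube. It meets at most one remaining set of each unassigned neighbour; discard that set and repeat. Each family loses at most $N-1$ sets, so every cube gets assigned.

Let $\Phi(x_c)+\partial E^c_t$ be a deformation in $U_c$ that violates the almost minimizing property. Choose continuous functions $\chi_c:X\to[0,1]$, supported in $\hat c$ and equal to $1$ on $c$. Set
\[\Psi(x)=\Phi(x)+\sum_c\partial E^c_{\chi_c(x)}.\]
This map is flat homotopic to $\Phi$ and has no concentration of mass. At each $x$ at most $N$ terms are non-zero, and they have disjoint supports, so their effects on the mass add up. The effect of a term on $\M(\Phi(x))$ differs by at most $\delta$ from its effect on $\M(\Phi(x_c))$. It is therefore at most $2\delta$, and at most $-(\Lambda-1)\delta$ if $x\in c$. Hence
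\[\M(\Psi(x))\leq\begin{cases}L+\delta+2(N-1)\delta-(\Lambda-1)\delta=L-\delta,&x\in Y,\\ L-\Lambda\delta+2N\delta=L-\delta,&x\notin Y.\end{cases}\]
By \ref{F:approx} this contradicts the definition of $L$.
\end{proof}

\begin{lemma}\label{L:sub}
Every tight sequence has a subsequence for which there are a finite set $Z$ and radii $r_p>0$ such that $T_j$ is $\delta_j$-almost minimizing, for all large $j$, in
\begin{enumerate}[label=(\roman*)]
\item a neighbourhood of any given $p\notin Z$;
\item any given open set $U\Subset B_{r_p}(p)\setminus\{p\}$, for every $p\in M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the finite unions of balls from a countable base. After passing to a diagonal subsequence, in each of these sets $T_j$ is $\delta_j$-almost minimizing either for all large $j$ or for only finitely many $j$. Call the set \emph{bad} in the second case. No $N$ bad sets are separated. If (i) failed at $N$ points, small bad neighbourhoods of these points would be separated. If (ii) failed at $p$ for every radius, we could choose bad sets $U_1,\dots,U_N$ with $d_a=\dist(p,U_a)>0$ and $U_{a+1}\subset B_{d_a/4}(p)$. These would be separated as well.
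\end{proof}

\begin{proposition}\label{P:reg}
A stationary varifold limit of a tight sequence is regular.
\end{proposition}
\begin{proof}
We verify \ref{F:reg} with $\epsilon_j=\Lambda\delta_j$. Let $A\Subset U\Subset B_{r_p}(p)\setminus\{p\}$ and fix a large $j$. Consider cycles that agree with $T_j$ outside $\overline A$ and have mass at most $\M(T_j)+\delta_j/2$. It suffices to show that any two of them which are close enough in the flat norm are joined by a deformation in $U$ of mass at most $\M(T_j)+\delta_j$.

If not, there are pairs $S_i,S_i'$ that cannot be so joined and that converge to a common flat limit $S$. Write $S_i=S+\partial E_i$ with $\Vol(E_i)\to0$. The indicator of $E_i$ is locally constant outside $\overline A$, so for large $i$ the set $E_i$ lies in a fixed compact subset of $U$. The same holds for $S_i'$. Along a subsequence, Lemma \ref{L:interp} with $\eta=\delta_j/2$ joins both cycles to $S$, a contradiction.
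\end{proof}

\section{Deformation theorem}\label{S:deform}

Given $X_1,\dots,X_d\in\X$ and $v\in\mb R^d$, let $F_v$ be the time-one flow of $\sum v_aX_a$. For a varifold $W$ put $A^W(v)=\|(F_v)_\#W\|(M)$. This function and its $v$-derivatives are continuous in $(W,v)$. We call $V$ \emph{$d$-unstable} if $D^2A^V(0)$ is negative definite for some choice of $d$ fields. The following is a variant of the deformation theorems in \cite{MN16,Li}.

\begin{theorem}[Deformation Theorem]\label{T:deform}
Let $\mc K$ be a compact set of varifolds, each of which is non-stationary or $(k+1)$-unstable. There is an open set $\mc O\supset\mc K$ such that, for each $\theta>0$, there is $\gamma>0$ with the following property. For every $\eta\in(0,1)$ and every $\Phi\in\Pi$ with $\sup\M(\Phi)\leq L+1$, there is $\Psi\in\Pi$ with the same domain such that
\begin{enumerate}[label=(\roman*)]
\item $\F(\Psi(x),\Phi(x))\leq\theta$ and $\M(\Psi(x))\leq\M(\Phi(x))+\eta$ for all $x$;
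\item $\M(\Psi(x))\leq\M(\Phi(x))+\eta-\gamma$ whenever $|\Psi(x)|\in\mc O$.
\end{enumerate}
\end{theorem}
\begin{proof}
By compactness, there are open $\F$-balls $\mathbf B_{\rho_l}(V_l)$, $1\leq l\leq J$, covering $\mc K$, families $F^l_v$, and $c\in(0,1)$, such that for each $l$ one of the following holds for all $W\in\mathbf B_{3\rho_l}(V_l)$ and $|v|\leq c$:
\[d=1\text{ and }(A^W)'(v)\leq-c,\qquad\text{or}\qquad d=k+1\text{ and }D^2A^W(v)\leq-2c\,\mathrm{Id}.\]
Let $\mc O=\bigcup\mathbf B_{\rho_l}(V_l)$. Choose $a\in(0,c]$ so that, for $|v|\leq a$, each $F^l_v$ moves cycles of mass at most $L+2$ by at most $\min\{\theta,\rho_1,\dots,\rho_J\}/J$ in $\F$. Put $\gamma=ca^2$.

Starting from $\Phi_0=\Phi$, we define
\[\Phi_l(x)=\big(F^l_{a\chi_l(x)e_l(x)}\big)_\#\Phi_{l-1}(x).\]
Here $\chi_l:X\to[0,1]$ is continuous, equals $1$ where $\F(|\Phi_{l-1}(x)|,V_l)\leq2\rho_l$, and vanishes where this distance is at least $3\rho_l$. In the first case take $e_l=1$. In the second case consider $w(x)=DA^{|\Phi_{l-1}(x)|}(0)\in\mb R^{k+1}$. Since $\dim X\leq k$, general position gives a nowhere vanishing continuous map $\tilde w$ with $|\tilde w-w|\leq\eta/J$. Take $e_l=-\tilde w/|\tilde w|$, so that $w\cdot e_l\leq\eta/J$. In both cases
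\[\M(\Phi_l(x))\leq\M(\Phi_{l-1}(x))+\eta/J-ca^2\chi_l(x)^2.\]
Thus $\Psi=\Phi_J$ satisfies (i). If $|\Psi(x)|\in\mathbf B_{\rho_l}(V_l)$, then $|\Phi_{l-1}(x)|\in\mathbf B_{2\rho_l}(V_l)$. So $\chi_l(x)=1$, which gives (ii).
\end{proof}

\begin{theorem}[Min-max Theorem]\label{T:minmax}
For every min-max sequence $\{\Phi_i\}$ there are $i_j\to\infty$, points $x_j$ and a tight sequence $T_j$ with $\F(T_j,\Phi_{i_j}(x_j))\to0$, such that $|T_j|$ converges to a regular varifold that is not $(k+1)$-unstable.
\end{theorem}
\begin{proof}
Let $\mc K$ be the set of varifold limits of tight sequences with $\F(T_j,\Phi_{i_j}(x_j))\to0$ for some $i_j\to\infty$ and $x_j$. It is compact by a diagonal argument. By Proposition \ref{P:reg}, if the theorem fails then Theorem \ref{T:deform} applies to $\mc K$. Let $\mc O$ be the resulting open set.

Fix $\theta>0$. Deform $\Phi_i$ with $\eta=1/i$, and use \ref{F:approx} to approximate the result within $1/i$ in $\F$ by an $\M$-continuous map $\Psi_i$. This is again a min-max sequence. Proposition \ref{P:pitts} provides a tight sequence $\Psi_i(x_i)$, and $\F(\Psi_i(x_i),\Phi_i(x_i))\leq\theta+1/i$. Since $\M(\Psi_i(x_i))\to L$, property (ii) shows that its varifold limits lie outside $\mc O$. Letting $\theta\to0$ and taking a diagonal sequence, we obtain an element of $\mc K\setminus\mc O$, which is absurd.
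\end{proof}

\section{Components of higher multiplicity}\label{S:mult}

In this section $T_j$ is a tight sequence as in Lemma \ref{L:sub}, and $|T_j|$ converges to a regular varifold $V$. Let $\Sigma$ be a component of $V$ with multiplicity $m$, and put $\Sigma^\circ=\Sigma\setminus(Z\cup\Touch(\Sigma))$. Our goal is the following.

\begin{theorem}\label{T:mult}
If $m\geq2$, then $q_\Sigma(\phi,\phi)\geq0$ for all $\phi\in C_c^\infty(\Sigma^\circ)$.
\end{theorem}

Fix an open set $\Sigma'\Subset\Sigma^\circ$ and a tubular neighbourhood of $\Sigma'$ whose fibres over $\partial\Sigma$ lie in $\partial M$. Locally it has coordinates $(x,z)$, with $x\in\Sigma'$ and $z$ determined up to sign, such that $\partial_z$ is tangent to $\partial M$ and is a unit normal along $\Sigma$. The area of a graph $z=v(x)$ has the form $\int F(x,v,Dv)\,dx$. The function $0$ is critical for this functional, with no constraint on $\partial\Sigma$, and the Hessian there is $q_\Sigma$.

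\subsection{Replacements}

\begin{lemma}\label{L:rigid}
Each $p\in\Sigma'$ has a neighbourhood $U=\Delta\times(-r,r)$, where $\Delta$ is a disk or a half-disk, such that:
\begin{enumerate}[label=(\roman*)]
\item $V=m|\Sigma|$ in $U$, and $T_j$ is $\delta_j$-almost minimizing in $U$ for large $j$;
\item if $W$ is stationary in $U$, has mass $L$ and equals $V$ outside a compact subset of $U$, then $W=V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Property (i) holds for small $U$ since $p\notin Z$. Choose coordinates $x$ centred and orthonormal at $p$, with $\partial\Sigma=\{x_1=0\}$ if $p\in\partial\Sigma$. Let $\Delta$ have radius $r$ and put $Y=\sum x_a\partial_{x_a}+z\partial_z$. For an $n$-plane $P$ let $\vartheta=|\nabla^Pz|$. We have $\partial_z=\nabla z+O(|z|)$, and $\dv_P\partial_z=O(|z|+\vartheta)$ because $\Sigma$ is minimal. Hence
\[\dv_P(z\partial_z)\geq\tfrac12\vartheta^2-C_1z^2,\qquad\dv_P(z^2Y)\geq(n-Cr)z^2-Cr|z|\vartheta.\]
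For small $r$, the field $X=z\partial_z+(C_1+1)z^2Y$ therefore satisfies $\dv_PX\geq z^2$ for all $P$. It is tangent to $\partial M$ and vanishes on $\Sigma$.

Test the stationarity of $W$ with $\chi X$, where $\chi$ is a cut-off function equal to $1$ near the set where $W\neq V$. Since $\dv_\Sigma(\chi X)=0$, we find $\spt\|W\|\cap U\subset\Sigma$. The constancy theorem \cite[41.1]{Si} gives $W=V$ away from $\partial\Sigma\cap U$. The masses are equal, so $W=V$.
\end{proof}

\begin{proposition}\label{P:replace}
Let $U$ be as above, let $\Omega\Subset\Delta$ be open and connected, and let $K=\overline\Omega\times[-\rho,\rho]$ with $\rho<r$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $S_j$ is obtained from $T_j$ by a deformation supported in $K$ of mass at most $\M(T_j)+\delta_j$, and $\M(S_j)\leq\M(T_j)$;
\item $f_j\geq0$ are smooth functions that vanish on $\spt S_j$ and on a fixed neighbourhood of $\partial M$, with $\|f_j\|_{C^1}\leq C\sqrt{\delta_j}$ and $\|f_j\|_{C^2}\leq C$.
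\end{enumerate}
Then there are cycles $S_j^*$, which also satisfy (a), with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\int f_j\,d\|S_j^*\|\leq\Lambda\delta_j$ for large $j$, and $|S_j^*|\to V$.
\item For $\Omega'\Subset\Omega$ and large $j$, the part of $S_j^*$ in $\Omega'\times(-\rho/2,\rho/2)$ consists of graphs $v_j^1<\dots<v_j^m$. They tend to $0$ in $C^1$, and smoothly if $f_j=0$.
\item $(v_j^{a+1}-v_j^a)/\sqrt{\delta_j}\to\infty$ locally uniformly in $\Omega$, for $1\leq a<m$.
\item Let $m\geq2$, $x_0\in\Omega$ and $w_j=v_j^m-v_j^1$. Every subsequence of $w_j/w_j(x_0)$ has a further subsequence converging locally uniformly to a smooth $w>0$ with $q_\Sigma(w,\varphi)=0$ for all $\varphi\in C_c^\infty(\Omega)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step I: Constrained minimization.}
Let $\M_j(S)=\int(1+f_j)\,d\|S\|$. This is the mass for the metric $\hat g_j=(1+f_j)^{2/n}g$. We have $\M_j\geq\M$ and $\M_j(S_j)=\M(S_j)$. Let $\mc C_j$ be the set of endpoints of deformations of $S_j$ supported in $K$ along which $\M_j\leq\M(S_j)+\delta_j$.

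Take a minimizing sequence $S_j+\partial E_i$ for $\M_j$ in $\mc C_j$, with $\M_j\leq\M(S_j)$. A subsequence of $E_i$ converges in $L^1$. By Lemma \ref{L:interp} for the metric $\hat g_j$, with $\eta=\delta_j$, the limit cycle $S_j^*$ lies in $\mc C_j$. It is thus a minimizer. It satisfies (a), and
\begin{itemize}
\item[$(*)$] no deformation of $S_j^*$ supported in $K$, along which $\M_j\leq\M_j(S_j^*)+\delta_j$, ends at a smaller value of $\M_j$.
\end{itemize}
The almost minimizing property of $T_j$ gives
\[\M(T_j)-\Lambda\delta_j\leq\M(S_j^*)\leq\M_j(S_j^*)\leq\M(T_j),\]
which proves the inequality in (i).

Any varifold limit $W$ of $|S_j^*|$ is stationary in $U$. Otherwise the flow of a field in $\X$ with compact support in $U$ would lower the mass of $S_j^*$ monotonically and by a fixed amount, for infinitely many $j$. Appending this flow to the deformation from $T_j$ would contradict the almost minimizing property. By Lemma \ref{L:rigid}, $W=V$.

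\medskip
\textbf{Step II: Sheeting.}
Suppose that $S_j^*+\partial E$ has smaller $\M_j$ than $S_j^*$, where $E\Subset B_s(y)\subset K$. Along the path $S_j^*+\partial(E\cap B_{ts}(y))$, the functional $\M_j$ exceeds $\M_j(S_j^*)$ by at most $C\|S_j^*\|(B_s(y))+Cs^n$. For small $s$ this contradicts $(*)$. So $S_j^*$ is locally minimizing for $\hat g_j$ in the interior of $K$, and \ref{F:min} applies. It is two-sided there because it bounds in $U$. It is stable by $(*)$, applied to short flows. Now (ii) follows from \ref{F:SS} away from $\partial M$ and from \ref{F:cpt} near $\partial M$, where $\hat g_j=g$.

Each $v_j^a$ is critical for $\int G_j(x,v,Dv)\,dx$, where $G_j=(1+f_j)F$, with no constraint on $\partial\Sigma$. By (b), the second derivatives of $G_j$ are uniformly bounded for $|Dv|\leq1$. So the difference $u>0$ of two sheets solves a homogeneous, uniformly elliptic equation in divergence form, with uniformly bounded coefficients and the natural boundary condition. On compact subsets of $\Omega$ we therefore have, uniformly in $j$, the Harnack inequality, H\"older estimates, and the Caccioppoli inequality
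\begin{equation}\label{E:cacc}
\int\xi^2|Du|^2\leq C\int u^2(\xi^2+|D\xi|^2).
\end{equation}
At $\partial\Sigma$ these follow by even reflection.

\medskip
\textbf{Step III: Separation of the sheets.}
Suppose that (iii) fails. By the Harnack inequality, along a subsequence $u=v_j^{a+1}-v_j^a\leq C_0\sqrt{\delta_j}$ on a fixed interior disk of $\Omega$. Since $n\geq2$, for any $\epsilon>0$ there is a smooth $\xi$ supported in this disk, with $0\leq\xi\leq1$, equal to $1$ on a smaller disk $D$, and with $\int\xi^2+|D\xi|^2\leq\epsilon$.

Replace the sheet $v_j^{a+1}$ by $v_j^{a+1}-t\xi u$, for $0\leq t\leq1$. The sheet is critical, so by Taylor's formula and \eqref{E:cacc} its $\hat g_j$-area increases by at most
\[C\int|D(\xi u)|^2+(\xi u)^2\leq CC_0^2\epsilon\,\delta_j.\]
Fix $\epsilon$ so that this is at most $\delta_j$. At $t=1$ two sheets coincide over $D$ and cancel. For large $j$, this lowers $\M_j$ by at least $\Area(D)-\delta_j>0$, contradicting $(*)$.

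\medskip
\textbf{Step IV: The Jacobi field.}
By Step II, $w_j/w_j(x_0)$ subconverges locally uniformly and weakly in $W^{1,2}_{loc}$ to some $w>0$. Tested against $\varphi$, each sheet satisfies the Euler--Lagrange equation of $F$ up to an error $C\|f_j\|_{C^1}\|\varphi\|_{C^1}=O(\sqrt{\delta_j})$. By (iii), this error is $o(w_j(x_0))$. Subtract the equations for $v_j^m$ and $v_j^1$, divide by $w_j(x_0)$, and use the $C^1$ convergence of the sheets. In the limit $q_\Sigma(w,\varphi)=0$. Elliptic regularity shows that $w$ is smooth.
\end{proof}

\subsection{Proof of Theorem \ref{T:mult}}
Choose $\Sigma'\supset\spt\phi$. Cover $\spt\phi$ by finitely many connected open sets $\Omega_i$ whose pairwise intersections are connected or empty, with $\Omega_i\Subset\Delta_i$ for neighbourhoods $U_i=\Delta_i\times(-r_i,r_i)$ as in Lemma \ref{L:rigid}. Fix $\rho<\min r_i$ and put $K_i=\overline\Omega_i\times[-\rho,\rho]$. For each pair $\alpha=\{i,l\}$, $i\neq l$, with $\Omega_i\cap\Omega_l\neq\emptyset$, choose disks
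\[D_\alpha'\Subset D_\alpha\Subset(\Omega_i\cap\Omega_l)\setminus\partial\Sigma\]
so that the closures $\overline D_\alpha$ are pairwise disjoint.

\medskip
\textbf{Step I: Reference sheets.}
Apply Proposition \ref{P:replace} in $\overline D_\alpha\times[-\rho,\rho]$ with $S_j=T_j$ and $f_j=0$. We obtain cycles $T_j+\partial E_{\alpha,j}$ with sheets $u^1_{\alpha,j}<\dots<u^m_{\alpha,j}$. Put $w_{\alpha,j}=u^m_{\alpha,j}-u^1_{\alpha,j}$.

\medskip
\textbf{Step II: Replacements tied to the reference sheets.}
Fix $i$ and let $S_j=T_j+\sum_{\alpha\ni i}\partial E_{\alpha,j}$. The deformations of Step I have disjoint supports, and none of them ends at a larger mass. Performing them one after another shows that $S_j$ satisfies (a) in $K_i$.

Let $\psi:\mb R\to[0,1]$ be smooth, with $\psi(0)=0$ and $\psi=1$ outside $(-1,1)$. Let $\zeta_\alpha\geq0$ have compact support in $D_\alpha\times(-\rho/2,\rho/2)$ and equal $1$ on $D_\alpha'\times(-\rho/4,\rho/4)$. Fix $R$ with $4\Lambda R^{-2}<\min_\alpha\Area(D_\alpha')$, and set
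\[\sigma_j=R\sqrt{\delta_j},\qquad f_j(x,z)=\sigma_j^2\sum_{\alpha\ni i}\zeta_\alpha(x,z)\prod_{a=1}^m\psi\Big(\frac{z-u^a_{\alpha,j}(x)}{\sigma_j}\Big).\]
The reference sheets are locally bounded in $C^2$, so (b) holds. Proposition \ref{P:replace} gives sheets $v_j^1<\dots<v_j^m$ over $\Omega_i$. Put $w_{i,j}=v_j^m-v_j^1$.

Consider the points of the new sheets over $D_\alpha'$ whose vertical distance from every reference sheet is at least $\sigma_j$. There $f_j\geq\sigma_j^2$, so by (i) these points have area at most $\Lambda R^{-2}$. Hence there is a set $P_j\subset D_\alpha'$, of at least half the area of $D_\alpha'$, over which each $v_j^b$ is within $\sigma_j$ of some $u^{a(b)}_{\alpha,j}$. By (iii), the new sheets are more than $2\sigma_j$ apart for large $j$. So $b\mapsto a(b)$ is strictly increasing, and therefore the identity. Using (iii) once more,
\begin{equation}\label{E:match}
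|w_{i,j}-w_{\alpha,j}|\leq2\sigma_j=o(w_{\alpha,j})\quad\text{on }P_j.
\end{equation}
None of the functions $w_{i,j}$, $w_{\alpha,j}$ depends on the local sign of $z$.

\medskip
\textbf{Step III: Patching.}
Consider one component of $\bigcup\Omega_i$. By (iv) and \eqref{E:match}, all the functions $w_{i,j}$, $w_{\alpha,j}$ in this component are locally comparable to a single sequence of numbers $\kappa_j>0$. After division by $\kappa_j$ they subconverge to positive Jacobi fields $w_i$, $w_\alpha$. For $i\in\alpha$, \eqref{E:match} gives $w_i=w_\alpha$ on $\limsup_jP_j$, a set of positive measure. By unique continuation $w_i=w_\alpha$ on $D_\alpha$, and then $w_i=w_l$ on the connected set $\Omega_i\cap\Omega_l$.

We obtain a positive function $w$ on $\bigcup\Omega_i$ with $q_\Sigma(w,\varphi)=0$ for all test functions $\varphi$ supported there. Taking $\varphi=\phi^2/w$ gives
\[q_\Sigma(\phi,\phi)=\int_\Sigma w^2|\nabla(\phi/w)|^2\geq0.\tag*{\qed}\]

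\section{Index estimates}\label{S:index}

\subsection{Generic smallness of touching sets}

\begin{lemma}\label{L:rough}
Let $B$ be a coordinate ball in $\partial M$ and let $\mc E\subset C^\infty(\overline B)$ be compact. For a residual set of $b\in C^\infty(\partial M)$, every $u\in\mc E$ with $u\geq b$ on $\overline B$ satisfies $\mc H^1(\{u=b\})=0$.
\end{lemma}
\begin{proof}
Let $\mc U_\epsilon$ be the set of $b$ such that the Hausdorff content $\mc H^1_\infty(\{u=b\})$ is less than $\epsilon$ for all such $u$. This set is open, because $\mc E$ is compact and contact sets are upper semicontinuous under uniform convergence. It remains to approximate a given $b_0$ in $C^l$, for any $l$, by elements of $\mc U_\epsilon$.

For small $s$, cover $\overline B$ by at most $Cs^{-n}$ coordinate balls $B_s(y_a)$ with $y_a\in\overline B$. Arrange that they fall into $C(n)$ classes, in each of which the balls $B_{2s}(y_a)$ are disjoint. Let $\beta_a$ be rescaled bump functions supported in $B_{2s}(y_a)$ and equal to $1$ on $B_s(y_a)$. Put
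\[b=b_0+\sum_at_a\beta_a,\]
where the $t_a$ are independent and uniformly distributed in $[0,s^{l+1}]$. Then $\|b-b_0\|_{C^l}\leq Cs$.

Let $\tau=s^{l+n+3}$. Call $a$ \emph{critical} for a function $u$ if the minimum of $u-b$ over $\overline B\cap\overline B_s(y_a)$ lies in $[-\tau,\tau]$. Fix $u$ and one class, and condition on the variables of the other classes. For $a$ in the fixed class, this minimum is then a constant minus $t_a$. So these indices are critical independently, each with probability at most $2s^{n+2}$. With $\ell=\lceil s^{-1/2}\rceil$, the probability that $\ell$ of them are critical is at most $(2Cs^2)^\ell\leq e^{-\ell}$.

The set $\mc E$ is bounded in $C^\mu$ for every $\mu$. Approximation by Taylor polynomials on a grid gives a $\tau$-net for $\mc E$ in $C^0$ with at most $\exp(C_\mu\tau^{-n/\mu}|\log\tau|)$ elements. For $\mu$ large and then $s$ small, this number is at most $\exp(s^{-1/3})$. By the union bound, we can choose the $t_a$ so that every element of the net has at most $C(n)\ell$ critical indices.

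If $u\in\mc E$ satisfies $u\geq b$ and touches $b$ in $B_s(y_a)$, then $a$ is critical for a nearest element of the net. Hence $\mc H^1_\infty(\{u=b\})\leq Cs\ell\leq Cs^{1/2}$, which is less than $\epsilon$ for small $s$.
\end{proof}

\begin{proposition}\label{P:thin}
Every metric $g$ on $M$ is a smooth limit of metrics for which all FBMHs satisfy $\mc H^{n-2}(\Touch(\Sigma))=0$.
\end{proposition}
\begin{proof}
For $n=2$ this follows from \ref{F:SWZ}. Let $n\geq3$. Take collar coordinates $(y,s)$ in $\widetilde M$ with $M=\{s\geq0\}$ near $\partial M$. For small $b\in C^\infty(\partial M)$, let $M_b$ be the corresponding domain $\{s\geq b(y)\}$, with the fixed metric of $\widetilde M$.

Near a touching point, a FBMH of $M_b$ is a minimal graph $s=u(y)\geq b(y)$ over the larger of two balls $B\Subset B'$ from a countable base, with $\|u\|_{C^2(B')}\leq R$ for some integer $R$. By Schauder estimates, $u|_{\overline B}$ lies in a compact set $\mc E(B,B',R)\subset C^\infty(\overline B)$ that does not depend on $b$. Lemma \ref{L:rough}, applied to these countably many sets, gives $b_j\to0$ in $C^\infty$ such that all touching sets in $M_{b_j}$ are $\mc H^1$-null, and so $\mc H^{n-2}$-null. Pull back the metric by diffeomorphisms $M\to M_{b_j}$ that tend smoothly to the identity.
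\end{proof}

\subsection{Compactness}
The next argument is that of \cite{Sh,GWZ}.

\begin{proposition}\label{P:closed}
Let $g_j\to g$ smoothly. Let $V_j$ be regular varifolds for $g_j$, with bounded mass and $\mc H^{n-2}$-null touching sets, that satisfy (i) and (ii) of Theorem \ref{T:main}. Then a subsequence converges to a regular varifold for $g$ that satisfies (i) and (ii).
\end{proposition}
\begin{proof}
Let $\Gamma_j$ be the regular set of $V_j$. It is stable in at least one of any $k+1$ disjoint open sets. So, after passing to a subsequence, there is a set $Z$ of at most $k$ points such that every other point has a small ball around it in which $\Gamma_j$ is stable for large $j$. In such a ball $\Gamma_j$ bounds modulo $2$ and is therefore two-sided. The multiplicities are bounded by the monotonicity formula.

By \ref{F:cpt}, a subsequence of $V_j$ converges to a stationary $V$ that is regular outside $Z$, with smooth convergence near the regular points outside $Z$. If $n\geq7$, then $Z$ may be added to the singular set. If $n\leq6$, the points of $Z$ are removable as in \cite[Theorem 1.1]{GWZ}. Thus $V=\sum m_i|\Sigma_i|$ is regular.

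Let $m_i\geq2$ and let $\Sigma'\Subset\Sigma_i\setminus Z$ be open and connected. Along a subsequence, the number of sheets of $\Gamma_j$ over $\Sigma'$ is constant; near touching points we take graphs in $\widetilde M$. If there is one sheet, it has multiplicity $m_i$ and so lies in a strongly stable component of $V_j$. If there are several, the normalized difference of the extreme sheets converges to a positive $w$ with $q_{\Sigma_i}(w,\cdot)=0$. In both cases $q_{\Sigma_i}\geq0$ on $C_c^\infty(\Sigma')$. Since $Z$ has zero capacity, (i) follows.

A space of normal fields on the components with $m_i=1$ on which the second variation is negative definite can be taken to vanish near $Z$. By smooth convergence it can then be transplanted to $\Gamma_j$. Its dimension is thus at most $k$. Together with (i), this gives (ii).
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Suppose first that all touching sets of FBMHs are $\mc H^{n-2}$-null. Let $V=\sum m_i|\Sigma_i|$ be given by Theorem \ref{T:minmax}. The set $Z\cup\Touch(\Sigma_i)$ has zero capacity, so Theorem \ref{T:mult} gives (i).

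If $\sum\Ind(\Sigma_i)>k$, then $\sum m_iQ_{\Sigma_i}$ is negative definite on a $(k+1)$-dimensional space of normal fields supported away from the touching sets. These fields extend to elements of $\X$ that vanish near the singular set. By the second variation formula, $V$ is then $(k+1)$-unstable, a contradiction. So $\sum\Ind(\Sigma_i)\leq k$, and (ii) follows from (i).

For a general metric, take $g_j\to g$ as in Proposition \ref{P:thin}. The class $\Pi$ does not depend on the metric, and its widths for $g_j$ converge to its width for $g$. Apply the first case to each $g_j$ and use Proposition \ref{P:closed}.\qed

\section{Morse index for generic metrics}\label{S:lower}

In this section $n\leq6$, and we prove Theorem \ref{T:equality}.

\subsection{Perturbation and local min-max}
The first lemma is the free boundary version of a step in \cite[\S8]{MN21}.

\begin{lemma}\label{L:indep}
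For a generic metric, the areas of distinct connected FBMHs are linearly independent over $\mb Q$.
\end{lemma}
\begin{proof}
By \ref{F:SWZ} we need only consider properly embedded non-degenerate FBMHs. By the implicit function theorem \cite[Theorem 35]{ACS} and second countability, they lie on countably many smooth branches $g\mapsto\Sigma_\alpha(g)$, each defined on an open set of metrics.

Consider a non-trivial finite integer combination $\sum c_\alpha\Area_g(\Sigma_\alpha(g))$, on the open set where the branches involved are defined and distinct. Its derivative along $e^{2t\varphi}g$ is $n\sum c_\alpha\int_{\Sigma_\alpha}\varphi$. This is non-zero for some $\varphi$, since distinct connected FBMHs meet in a null set. So each of these countably many combinations vanishes on a nowhere dense set.
\end{proof}

Fix a metric as in \ref{F:SWZ} and Lemma \ref{L:indep}. Let $\Pi=\mc P_k$ and $L=\omega_k$. Let $\Sigma$ be the two-sided hypersurface of area $L$ given by \ref{F:SWZ}, regarded also as a cycle. Then $|\Sigma|$ is the only regular varifold of mass $L$.

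\begin{lemma}\label{L:flat}
If a tight sequence satisfies $|T_j|\to|\Sigma|$, then $\F(T_j,\Sigma)\to0$.
\end{lemma}
\begin{proof}
Let $T$ be a subsequential flat limit. By the constancy theorem it is a union of components of $\Sigma$. Apply Proposition \ref{P:replace}, with $S_j=T_j$ and $f_j=0$, in a small set $K$ centred on any given component. A flat limit of $S_j^*$ is again a union of components, by (i). It contains the given one by (ii), and it agrees with $T$ outside $K$. Hence $T=\Sigma$.
\end{proof}

Let $I=\Ind(\Sigma)$, and let $\varphi_1,\dots,\varphi_I$ be orthonormal eigenfunctions of $q_\Sigma$ with negative eigenvalues. Extend the fields $\varphi_a\nu$ to elements of $\X$, and let $F_v$, $v\in\mb R^I$, be as in Section \ref{S:deform}. We write $F_vT$ for $(F_v)_\#T$.

The next lemma is a version of White's local min-max theorem \cite{Wh}; see \cite[\S6]{MN21}, and \cite{JZZ} for a free boundary version with integer coefficients. We prove the form we need by the penalization method of \cite{AFM,IM}.

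\begin{lemma}\label{L:local}
For every small $a>0$, $\Sigma$ has a flat neighbourhood in which each cycle $T$ admits some $v$, $|v|\leq a$, such that $\M(F_vT)>L$ or $F_vT=\Sigma$.
\end{lemma}
\begin{proof}
Take a tubular neighbourhood of $\Sigma$ with coordinates $(x,z)$ as in Section \ref{S:mult}. Extend each $\varphi_a$ to a smooth function supported in it. For a set $E$ of finite perimeter put
\[P(E)=\Big(\int_E\operatorname{sgn}(z)\varphi_a\Big)_{a=1}^I,\qquad\mathbf E(E)=\M(\Sigma+\partial E)+\lambda|P(E)|^2.\]
By non-degeneracy we can fix $\lambda$ so that $\frac12q_\Sigma(u,u)+\lambda\sum_a(\int u\varphi_a)^2\geq c\|u\|_{W^{1,2}}^2$ with $c>0$. By Taylor's formula, $\mathbf E(E)>L$ when $E$ is the region between $\Sigma$ and a non-zero $C^1$-small graph.

We claim that $\mathbf E(E)>L$ whenever $\Vol(E)$ is positive and small. Suppose instead that $\mathbf E(E_i)\leq L$ and $0<\epsilon_i=\Vol(E_i)\to0$. Apply the divergence theorem to a field in $\X$ of length at most $1$ that is supported in the tubular neighbourhood and extends $\nu$. This gives $\M(\Sigma+\partial E)\geq L-C\Vol(E)$ for all $E$, with $C>0$.

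Let $R_i$ minimize $\mathbf E(E)+2C|\Vol(E)-\epsilon_i|$. Comparison with $E_i$ gives $\mathbf E(R_i)\leq L$ and $\frac23\epsilon_i\leq\Vol(R_i)\leq2\epsilon_i$. So $S_i=\Sigma+\partial R_i$ converges to $\Sigma$ in $\F$. The penalty terms are Lipschitz in $L^1$, and hence $|\delta S_i(X)|\leq C'\int|X|\,d\|S_i\|$ for all $X\in\X$. By the theorems of Allard \cite{Si} and Gr\"uter--Jost \cite{GJ}, $S_i$ is a graph tending to $0$ in $C^1$. It is not the zero graph, so $\mathbf E(R_i)>L$. This contradiction proves the claim.

For $T$ near $\Sigma$, write $P(T)=P(E)$, where $T=\Sigma+\partial E$ and $\Vol(E)$ is small. We have $P(F_v\Sigma)=v+O(|v|^2)$. So $P(F_vT)\cdot v>0$ on $|v|=a$, if $a$ is small and $T$ is close to $\Sigma$. By Brouwer's theorem, $P(F_vT)=0$ for some $|v|\leq a$. The claim now gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T:equality}}
Suppose that $I\neq k$. We construct a min-max sequence whose slices of nearly maximal mass stay away from $\Sigma$.

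Fix a small $a$ as in Lemma \ref{L:local} and $c>0$ such that $D^2A^W\leq-2c\,\mathrm{Id}$ on $D=\{|v|\leq a\}$, for all $W$ near $|\Sigma|$. Then $\M(F_v\Sigma)\leq L-c|v|^2$. For $T=\Sigma+\partial E$ near $\Sigma$ in $\F$, let $H(T,t)=T+\partial(E\cap G_t)$ be the contraction to $\Sigma$ given by Lemma \ref{L:interp}(ii). Taking $\eta$ small in that lemma and then $T$ close to $\Sigma$, we make $H(T,t)$ as close to $\Sigma$ in $\F$ as we wish, by \ref{F:basic}. So there is $\rho>0$ such that, whenever $\F(T,\Sigma)\leq3\rho$, the concavity above holds for $W=|T|$ and
\begin{equation}\label{E:contract}
\M(F_vH(T,t))\leq L-ca^2/2\qquad\text{for }|v|=a,\ t\in[0,1].
\end{equation}
We also require that Lemma \ref{L:local} apply when $\mc F(T-\Sigma)\leq3\rho$.

Let $\Phi_i:X_i\to\mc Z$ be a min-max sequence. Subdivide $X_i$ finely. Let $Y$ be the union of the closed simplices that meet $\{\F(\Phi_i,\Sigma)\leq2\rho\}$, let $X'$ be the union of the others, and put $B=X'\cap Y$. Then $\F(\Phi_i,\Sigma)>2\rho$ on $X'$, and $\F(\Phi_i,\Sigma)\leq3\rho$ on $Y$.

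\medskip
\textbf{Step I: For large $i$, $w(x)=DA^{|\Phi_i(x)|}(0)$ has no zero on $B$.}
Otherwise, along a subsequence, there are $x_i\in B$ with
\[\M(F_v\Phi_i(x_i))\leq\M(\Phi_i(x_i))-c|v|^2\quad\text{for all }v\in D.\]
A flat limit $T$ of $\Phi_i(x_i)$ then satisfies $\M(F_vT)\leq L-c|v|^2$. Lemma \ref{L:local} forces $T=\Sigma$. By \ref{F:basic} the convergence holds in $\F$, which is impossible on $B$. When $I=0$, this says that $B$ is empty.

\medskip
\textbf{Step II: Replacing $Y$ by a cell.}
Put $e=-aw/|w|:B\to\partial D$ and extend it continuously to $e:Y\to D$. For $x\in Y$ define
\[\Theta(x,t)=\begin{cases}F_{te(x)}\Phi_i(x),&0\leq t\leq1,\\ F_{e(x)}H(\Phi_i(x),t-1),&1\leq t\leq2.\end{cases}\]
Form $\widehat X=X'\cup(B\times[0,2])\cup D$ by gluing $(x,0)$ to $x\in X'$ and $(x,2)$ to $e(x)\in\partial D$. Define $\Psi$ on the three pieces by $\Phi_i$, by $\Theta$, and by $v\mapsto F_v\Sigma$. This map is flat continuous and has no concentration of mass.

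The space $X^+=X'\cup(B\times[0,2])\cup Y$, glued along the inclusions, is homotopy equivalent to $X_i$ by collapsing the cylinder. It maps to $\widehat X$ by using $e$ on $Y$. Consider the homotopy that equals $\Phi_i$ on $X'$, $\Theta(x,st)$ on $B\times[0,2]$, and $\Theta(x,2s)$ on $Y$, for $s\in[0,1]$. It joins the pull-backs of $\Phi_i$ and $\Psi$ to $X^+$. Hence $\Psi^*\bar\lambda^k\neq0$.

Let $\widehat X^\circ$ be $\widehat X$ with the open cell $D\setminus\partial D$ removed. Since $I\neq k$,
\[H^k(\widehat X,\widehat X^\circ;\mb Z_2)=H^k(D,\partial D;\mb Z_2)=0.\]
So $\Psi^*\bar\lambda^k$ remains non-zero on $\widehat X^\circ$.

\medskip
\textbf{Step III: The new sweepouts avoid $\Sigma$.}
For $x\in B$ and $t\leq1$, concavity gives $\M(\Theta(x,t))\leq\M(\Phi_i(x))-ca^2t^2$. For $t\geq1$ we have \eqref{E:contract}. Choose $t_0\in(0,1)$, independent of $i$, so that $\F(\Theta(x,t),\Phi_i(x))\leq\rho/2$ for $t\leq t_0$. Put $\gamma=ca^2t_0^2/2$.

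For large $i$, the mass of $\Psi$ on $\widehat X^\circ$ is at most $\sup\M(\Phi_i)$, and it is at most $L-\gamma$ outside $X'\cup(B\times[0,t_0])$. At each point of the latter set, $\Psi$ is $\F$-continuous and has $\F$-distance at least $3\rho/2$ from $\Sigma$.

Compose $\Psi$ with a homotopy equivalence from a finite simplicial complex to $\widehat X^\circ$, restrict to the $k$-skeleton, and apply \ref{F:approx}. We obtain a min-max sequence $\Psi_i\in\mc P_k$ such that
\[\M(\Psi_i(x))\geq L-\gamma/2\quad\Longrightarrow\quad\F(\Psi_i(x),\Sigma)>\rho.\]
Theorem \ref{T:minmax} gives a tight sequence asymptotic to slices of $\Psi_i$, whose limit is regular and has mass $L$. This limit is $|\Sigma|$. By Lemma \ref{L:flat} the slices converge to $\Sigma$ in $\F$, a contradiction. Hence $\Ind(\Sigma)=k$.\qed

\appendix
\section{An interpolation lemma}

Results of this type go back to Pitts \cite[\S3]{Pi}; see also \cite{CLS}.

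\begin{lemma}\label{L:interp}
Let $S\in\mc Z$ and $\eta>0$. Let $S_i=S+\partial E_i$ have bounded mass, with $\Vol(E_i)\to0$.
\begin{enumerate}[label=(\roman*)]
\item After passing to a subsequence, there is an increasing family of open sets $G_t$, with $G_0=\emptyset$ and $G_1=M$, such that for large $i$ the path $S_i+\partial(E_i\cap G_t)$ is a deformation from $S_i$ to $S$ of mass at most $\M(S_i)+\eta$.
\item One family $G_t$, depending only on $S$ and $\eta$, works for all sequences with $\F(S_i,S)\to0$, without passing to a subsequence.
\end{enumerate}
In both cases $\|S_i+\partial(E_i\cap G_t)\|\leq\|S_i\|+\|S\|+\mc H^n\llcorner\partial G_t$, and $\partial G_t$ lies in a bounded number of small geodesic spheres.
\end{lemma}
\begin{proof}
Cover $M$ by finitely many balls $B_l=B_{r_l}(p_l)$ so small that
\[\|S\|(B_{2r_l}(p_l))+\mc H^n(\partial B_s(p_l))\leq\eta/2\quad\text{for }s\leq2r_l.\]
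Let $G_t$ be obtained by growing these balls one at a time. Thus $G_t=O\cup B_s(p_l)$, where $O=B_1\cup\dots\cup B_{l-1}$ and $s\leq r_l$.

The cycle $S_i+\partial(E_i\cap G_t)$ equals $S$ in $G_t$, equals $S_i$ outside $\overline G_t$, and has multiplicity at most one on $\partial G_t$. This gives the last assertion, and hence the absence of concentration of mass. Identifying $E_i$ with its set of density points, we also get
\[\M\big(S_i+\partial(E_i\cap G_t)\big)\leq\|S\|(O)+\|S_i\|(M\setminus O)+\eta/2+\epsilon_i,\]
where
\[\epsilon_i=\sum_l\big(2\|S_i\|+\|S\|+\mc H^n\llcorner E_i\big)(\partial B_l).\]
There are finitely many sets $O$, and $\|S\|(O)\leq\|S_i\|(O)+o(1)$ for each of them by lower semicontinuity. So it suffices to arrange that $\epsilon_i\to0$.

For (i), increase the radii slightly so that no $\|S_i\|$ and not $\|S\|$ charges the spheres, and so that $\mc H^n(E_i\cap\partial B_l)\to0$ along a subsequence. This is possible by the coarea formula.

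For (ii), choose spheres that are transverse to $\partial M$ and not charged by $\|S\|$. Then $\|S_i\|(\partial B_l)\to0$ by varifold convergence. If $N_\tau$ is the closed $\tau$-neighbourhood of $\partial B_l$, the trace inequality gives
\[\mc H^n(E_i\cap\partial B_l)\leq C(\|S_i\|+\|S\|)(N_\tau)+C\tau^{-1}\Vol(E_i).\]
Let $i\to\infty$ and then $\tau\to0$.
\end{proof}

\end{document}
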